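\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\test}{\mathfrak t}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}

\title[Nodal Domains for Generic Metrics]{Local Universality and Growth of Nodal Domains for Generic Metrics with an Elliptic Closed Geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

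\begin{document}

\begin{abstract}
We study the nodal domains of individual Laplace eigenfunctions on a closed manifold of dimension $n\ge2$. For a Baire generic smooth metric with an elliptic closed geodesic, we prove that the $j$-th eigenfunction has at least $cj$ nodal domains for infinitely many $j$. This is the largest order allowed by Courant's theorem. The same lower bound holds for critical points of each index and for nodal components of each possible Euclidean topological type. These global results follow from a local one: every solution of the Helmholtz equation on $\R^n$ is approximated, at the wavelength scale and on a set of volume bounded below, by infinitely many eigenfunctions. No symmetry of the metric is assumed.
\end{abstract}

\maketitle

\section{Introduction}

We prove lower bounds of optimal order for the number of nodal domains of Laplace eigenfunctions, for generic metrics in an open set. Let $M$ be a compact, connected, smooth manifold without boundary, of dimension $n\ge2$. For a smooth metric $g$, let $\Delta=\Delta_g$ be the nonnegative Laplacian, and let $\{\varphi_j\}_{j\ge1}$ be a real orthonormal basis of $L^2(M,g)$ with
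\[
\Delta\varphi_j=\lambda_j^2\varphi_j,\qquad 0=\lambda_1<\lambda_2\le\lambda_3\le\cdots.
\]
Write $N(\varphi)$ for the number of connected components of $\{\varphi\ne0\}$. Courant's theorem gives $N(\varphi_j)\le j$. There is no general lower bound, since Stern and Lewy \cite{Lew} found spherical harmonics of arbitrarily high degree with two or three nodal domains. Hoffmann-Ostenhof \cite{HO} asked whether one always has
\begin{equation}\label{E:HO}
\limsup_{j\to\infty}N(\varphi_j)=\infty .
\end{equation}
The cases in which \eqref{E:HO} is known rely on separation of variables, a symmetry, or a boundary (see Section \ref{S:prior}). To our knowledge it was not known for the generic metric in any nonempty $C^\infty$-open set of metrics on a closed manifold.

Much more is known about random combinations of eigenfunctions. Canzani and Hanin \cite{CH} analyze them by rescaling to balls of radius comparable to $\lambda^{-1}$. There they converge to \emph{frequency $1$ functions}, that is, real solutions of $\Delta F=F$ on $\R^n$. The linear independence of exponentials on the unit sphere shows that these limits are flexible, and global statements are then assembled from the wavelength balls. We also work on wavelength balls, but with exact eigenfunctions. The flexibility that \cite{CH} obtains from Gaussian coefficients will come from conformal perturbations of the metric of size $\lambda^{-1}$.

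Call a closed geodesic \emph{elliptic} if its linearized Poincar\'e map has $2n-2$ distinct eigenvalues, all on the unit circle. Let $\mathcal E(M)$ be the set of smooth metrics with an elliptic closed geodesic, with the $C^\infty$ topology. This set is open and nonempty for every $M$ (Section \ref{S:sufficient}). A subset is \emph{residual} if it contains a countable intersection of dense open sets. Let $\Crit_q(\varphi)$ count the nondegenerate critical points of $\varphi$ of index $q$, and let $N_\Sigma(\varphi)$ count the regular components of $\varphi^{-1}(0)$ diffeomorphic to $\Sigma$.

\begin{theorem}\label{T:Global}
There is a residual set $\mathcal R\subset\mathcal E(M)$ such that every $g\in\mathcal R$ satisfies
\begin{equation}\label{E:domains}
\limsup_{j\to\infty}\frac{N(\varphi_j)}{j}>0 .
\end{equation}
Moreover, for every $q\in\{0,\dots,n\}$ and every closed connected smooth hypersurface $\Sigma\subset\R^n$,
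\begin{equation}\label{E:crits}
\limsup_{j\to\infty}\frac{\Crit_q(\varphi_j)}{j}>0
\qquad\text{and}\qquad
\limsup_{j\to\infty}\frac{N_\Sigma(\varphi_j)}{j}>0 .
\end{equation}
\end{theorem}

In low regularity the hypothesis on the geodesic flow can be dropped.

\begin{corollary}\label{C:low}
On every $M$, relation \eqref{E:HO} holds for a residual set in the space of all $C^1$ metrics. On $S^2$ it holds for a residual set in the space of all $C^2$ metrics.
\end{corollary}

\begin{remark}
Theorem \ref{T:Global} answers Hoffmann-Ostenhof's question for generic metrics in $\mathcal E(M)$. It does not answer it for every metric, and it says nothing about negatively curved ones. We also obtain no lower bound on the density of the subsequence.
\end{remark}

We deduce Theorem \ref{T:Global} from a description of the eigenfunctions on wavelength balls, given in Section \ref{S:local}. We first review earlier work and define the dynamical structure that the proof uses.

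\subsection{Prior results}\label{S:prior}
Jung and Zelditch proved that $N(\varphi_j)\to\infty$ along a density one subsequence on negatively curved surfaces with a suitable isometric involution \cite{JZ1}, and on nonpositively curved surfaces with concave boundary \cite{JZ2}. Zelditch \cite{Zel} made the growth logarithmic in the first setting. For Maass forms there are results of Ghosh, Reznikov and Sarnak \cite{GRS} and of Jang and Jung \cite{JJ}. These proofs are two-dimensional. They count sign changes along a distinguished curve and apply Euler's formula. In dimension three, Jung and Zelditch \cite{JZ3} found circle bundles on which a density one sequence of eigenfunctions has just two nodal domains. For critical points, Jakobson and Nadirashvili \cite{JN} constructed a metric with a sequence of eigenfunctions whose number of critical points stays bounded.

Growth of order $\lambda^n$ is known for random waves, by work of Nazarov and Sodin \cite{NS1,NS2}. Canzani and Sarnak \cite{CS} showed that all the types $\Sigma$ then occur. Bourgain \cite{Bou} and Buckley and Wigman \cite{BW} obtained this order of growth for deterministic eigenfunctions on the square torus. Ingremeau related the nodal count to local limits of eigenfunctions \cite{Ing1}, and bounded it below for sums of distorted plane waves on noncompact surfaces \cite{Ing2}.

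The property that eigenfunctions approximate every frequency $1$ function at the wavelength scale is called inverse localization. Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} proved it for round spheres and square tori, using the large multiplicities of the eigenvalues. Enciso, Garc\'ia-Ruiz and Peralta-Salas \cite{EGP} showed that it fails for generic flat tori.

Finally, quasimodes attached to invariant tori go back to Lazutkin \cite{Laz} and Colin de Verdi\`ere \cite{CdV}. As Arnold \cite{Arn} pointed out, a quasimode need not be close to an eigenfunction. Gomes and Hassell \cite{GH} used a parameter in the operator to show that eigenfunctions do scar on individual tori in dimension two.

\subsection{KAM families}
Let $\pi:S^*M\to M$ be the unit cosphere bundle, $G^t$ the geodesic flow, and $\T^n=\R^n/\Z^n$. A vector $\omega\in\R^n$ is \emph{Diophantine} if there are $c,C>0$ with $|\omega\cdot k|\ge c|k|^{-C}$ for all $k\in\Z^n\setminus\{0\}$.

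\begin{definition}\label{D:KAM}
A metric $g$ \emph{carries a KAM family} if there are an open ball $B\subset\R^{n-1}$, a set $\Omega\subset B$ of positive measure, and a smooth embedding $\Phi:\T^n\times B\to S^*M$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $\nu\in\Omega$, the torus $\Lambda_\nu=\Phi(\T^n\times\{\nu\})$ is Lagrangian in $T^*M$, and
\[
G^t\Phi(\theta,\nu)=\Phi(\theta+t\omega_\nu,\nu)
\]
for some Diophantine $\omega_\nu$.
\item The image of $\pi\circ\Phi$ is not dense in $M$.
\end{enumerate}
\end{definition}

\subsection{Local universality of eigenfunctions}\label{S:local}
Given a frequency $\lambda$, a function $\varphi$ on $M$, a point $x$ and a linear isometry $e:\R^n\to T_xM$, set
\[
\varphi^{x,e}(y):=\varphi\big(\exp_x(ey/\lambda)\big),\qquad y\in\R^n .
\]
A \emph{test} is a quadruple $\test=(F,R,k,\ep)$, where $F$ is a frequency $1$ function, $R,\ep>0$ and $k\in\mathbb N$. Let $B_R\subset\R^n$ be the closed ball of radius $R$ about $0$. For an eigenfunction $\varphi$ with eigenvalue $\lambda^2$ define the open set
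\[
\mathcal X_\test(\varphi):=\big\{x\in M:\ \norm{\varphi^{x,e}-F}_{C^k(B_R)}<\ep\ \text{ for some }e\big\}.
\]
Here $\varphi$ need not be normalized, but the same normalization is used at every $x$.

\begin{theorem}[Local universality]\label{T:Local}
There is a residual set $\mathcal R\subset\mathcal E(M)$ with the following property. For every $g\in\mathcal R$ and every test $\test$ there is $c>0$ such that infinitely many simple eigenvalues of $\Delta_g$ have an eigenfunction $\varphi$ with $\vol_g\mathcal X_\test(\varphi)>c$.
\end{theorem}

Berry's random wave conjecture \cite{Ber} predicts, for chaotic geodesic flows, that $\varphi_j^{x,e}$ is approximately Gaussian when $x$ is random. In particular every frequency $1$ function should appear with positive probability. Theorem \ref{T:Local} establishes this last property along subsequences, for flows that are not ergodic. It follows by a category argument from the next result, which has no genericity assumption.

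\begin{theorem}\label{T:Perturb}
Suppose that $g$ carries a KAM family, and let $\test$ be a test. There are $c>0$, a sequence $\lambda\to\infty$, and smooth metrics $g_\lambda$ conformal to $g$, with
\[
\norm{g_\lambda-g}_{C^s}=O(\lambda^{-1})\qquad\text{for every }s,
\]
such that $\lambda^2$ is a simple eigenvalue of $\Delta_{g_\lambda}$ and has an eigenfunction $\varphi$ with $\vol_{g_\lambda}\mathcal X_\test(\varphi)>c$.
\end{theorem}

\subsection{Sufficient conditions for KAM families}\label{S:sufficient}
The set $\mathcal E(M)$ is open, because an elliptic closed geodesic is nondegenerate and simple unimodular eigenvalues of a symplectic matrix remain on the unit circle under perturbation. Say that an elliptic closed geodesic is of \emph{twist type} if its Poincar\'e map has no resonances of order at most $4$ and the matrix of its first Birkhoff invariants is invertible. This is an open condition on the metric. We use two classical results.
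\begin{enumerate}[label=(\alph*)]
\item (Klingenberg--Takens \cite{KT}.) An arbitrarily $C^\infty$-small perturbation of $g$ preserves a given closed geodesic and places a given finite jet of its Poincar\'e map in any prescribed open, dense, conjugation invariant set of symplectic jets.
\item (KAM theorem, with Whitney smooth dependence on the frequency \cite{Pos,Laz}.) Every neighborhood in $S^*M$ of an elliptic closed orbit of twist type contains the image of an embedding $\Phi$ satisfying Definition \ref{D:KAM}(i).
\end{enumerate}
Condition (ii) holds when the neighborhood in (b) is small. Therefore
\begin{equation}\label{E:U}
\begin{gathered}
\text{$\mathcal E(M)$ has an open dense subset $\mathcal U$}\\
\text{all of whose elements carry a KAM family.}
\end{gathered}
\end{equation}
This is all that we use about $\mathcal E(M)$. Theorems \ref{T:Global} and \ref{T:Local} hold for any open set of metrics with property \eqref{E:U}.

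On every $M$, the set $\mathcal E(M)$ is $C^1$-dense among all metrics. To see this, start from an embedded closed geodesic $\gamma$. One always exists if $n=2$, and one exists for generic $g$ if $n\ge3$ \cite{Rad}. In Fermi coordinates $(s,y)$ along $\gamma$ let
\[
f=\tfrac12\,\zeta(|y|/\delta)\,A(s)y\cdot y,
\]
where $\zeta$ is a cutoff equal to $1$ near $0$ and $A$ is a symmetric endomorphism of the normal bundle. The metric $e^{2f}g$ is $O(\delta)$-close to $g$ in $C^1$. It has $\gamma$ as a geodesic, with the same parallel transport, and the curvature term in the Jacobi equation changes by $-A$. Choose $A$ to make that term equal to $\kappa^2\,\mathrm{Id}$. The linearized Poincar\'e map is then the tensor product of a plane rotation with the holonomy. For generic $\kappa>0$ all its eigenvalues are Krein definite, so they stay on the unit circle under small perturbations. By (a) they can be made distinct.

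On $S^2$ more is known. The set $\mathcal E(S^2)$ is $C^2$-dense \cite{CO}. It is also $C^\infty$-dense among the strictly $1/4$-pinched metrics, since these have a nonhyperbolic closed geodesic \cite{BTZ}.

\subsection{Novel aspects of the paper}
We use wavelength balls as in \cite{CH}, where independence of exponentials also appears. The stable nodal domain used in Section \ref{S:global} is the barrier of \cite{NS1}, and the calculus in Section \ref{S:WKB} is classical. Three steps appear to be new.

First, a potential $\lambda V$ with $V$ bounded in $C^\infty$ corresponds to a conformal change of size $\lambda^{-1}$. We show that such a potential can give any finite number of suitably chosen tori the same quasi-eigenvalue, while also prescribing the phase of every sheet above a point. This replaces the multiplicities that spheres and square tori provide.

Second, we turn a superposition of these quasimodes into an exact, simple eigenfunction. We need no information about the other eigenfunctions with nearby eigenvalues. The error is moved, by a duality argument of the kind used in control theory, to the set where the quasimode is bounded below. There it is absorbed into the potential by division.

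Third, the constant in Theorem \ref{T:Perturb} comes from the pigeonhole principle, and Baire's theorem makes it locally uniform in $g$. Thus no equidistribution of phases is required.

\subsection{Outline}
Section \ref{S:freq1} contains two facts about frequency $1$ functions. In Section \ref{S:quasi} we construct quasimodes with prescribed local limits. Theorems \ref{T:Local} and \ref{T:Perturb} are proved in Section \ref{S:localproof}, and Theorem \ref{T:Global} and Corollary \ref{C:low} in Section \ref{S:global}.

We write $h=1/\lambda$. A family of smooth functions is $O(h^m)$ if each of its $C^s$ norms is $O(h^m)$, and it is $O(h^\infty)$ if this holds for all $m$. Norms without a subscript are those of $L^2(M,g)$.

\section{Analysis of Frequency $1$ Functions on $\R^n$}\label{S:freq1}

In \cite[Section 2]{CH}, independence of exponentials on $S^{n-1}$ is used to prescribe values and gradients of a frequency $1$ function. We need a related statement in which only a small set of directions is available.

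\begin{proposition}[Density]\label{P:density}
Let $A\subset S^{n-1}$ have positive measure. Every frequency $1$ function is a limit in $C^k(B_R)$ of finite sums $\sum_l\gamma_l\cos(\xi_l\cdot y+t_l)$ with $\xi_l\in A$, $\gamma_l>0$ and $t_l\in\R$.
\end{proposition}

\begin{proof}
Let $T$ be a continuous linear functional on $C^k(B_R)$ that annihilates these sums. The real analytic function $\xi\mapsto T(e^{i\xi\cdot y})$ vanishes on $A$. Since $S^{n-1}$ is connected, it vanishes on $S^{n-1}$. Hence $T$ annihilates
\[
\int_{S^{n-1}}e^{i\xi\cdot y}Y(\xi)\,d\xi=c_{n,\ell}\,|y|^{1-\frac n2}J_{\ell+\frac n2-1}(|y|)\,Y(y/|y|),\qquad c_{n,\ell}\ne0,
\]
for every spherical harmonic $Y$ of any degree $\ell$. A frequency $1$ function $F$ has an expansion in these functions that converges with all derivatives on compact sets. Thus $T(F)=0$, and the Hahn--Banach theorem gives the result.
\end{proof}

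\begin{proposition}[Non-degeneracy]\label{P:nondeg}
Let $F(y)=\sum_{b=1}^mA_b\cos(\xi_b\cdot y+\tau_b)$, where $m\ge1$, $A_b>0$, and the $2m$ unit vectors $\pm\xi_b$ are distinct. If $F_j\to F$ uniformly on $B_r$ and $\delta_j\to0$, then the measure of $\{y\in B_r:|F_j(y)|<\delta_j\}$ tends to $0$.
\end{proposition}

\begin{proof}
The exponentials $e^{\pm i\xi_b\cdot y}$ are linearly independent. So $F$ is a nonzero real analytic function, and its zero set is null. A point with $F(y)\ne0$ lies in only finitely many of the given sets. The claim follows by dominated convergence.
\end{proof}

\section{Quasimodes with Prescribed Local Limits}\label{S:quasi}

Throughout this section $g$ carries a KAM family and $\test=(F,R,k,\ep)$ is a fixed test. Our goal is the following statement.

\begin{proposition}\label{P:quasi}
There are $c>0$ and compact sets $D,D'\subset M$, with $D$ in the interior of $D'$, such that for all large $\lambda$ there exist real functions $V,u\in C^\infty(M)$ with the following properties.
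\begin{enumerate}[label=(Q\arabic*)]
\item $V=O(1)$, $\supp V\subset D$, $\norm{u}_{H^s}=O(\lambda^s)$ for all $s\ge0$, and
\[
(\Delta-\lambda^2-\lambda V)u=O(h^\infty).
\]
On $D'$, the derivatives of $u$ of order $j$ are bounded by $C_j\lambda^j$.
\item For each $r>0$ there is $\delta>0$ such that, for large $\lambda$ and all $x\in D'$, we have $|u|\ge\delta$ on at least half the volume of the ball $B(x,rh)$.
\item There is a set $Y\subset D$ of volume at least $2c$ such that each $x\in Y$ satisfies $\norm{u^{x,e}-F}_{C^k(B_R)}<3\ep/4$ for some $e$.
\end{enumerate}
\end{proposition}

\subsection{Choice of the tori}\label{S:tori}
We start with three observations about a KAM family.

\emph{Regular points are dense.} Let $\nu\in\Omega$. Along an orbit in $\Lambda_\nu$, the tangent spaces to $\Lambda_\nu$ form a Lagrangian family of Jacobi fields, and the focal points of such a family are isolated. Hence $\pi|_{\Lambda_\nu}$ is a local diffeomorphism on a dense open subset of $\Lambda_\nu$.

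\emph{The tori are not reversible.} Let $\iota(x,\xi)=(x,-\xi)$ and $\nu\in\Omega$. We claim that $\iota\Lambda_\nu\cap\Lambda_\nu=\emptyset$. Both sets are minimal for the flow, so otherwise they coincide. In the coordinate $\theta$ we then have $\iota(\theta+t\omega_\nu)=\iota(\theta)-t\omega_\nu$, and hence $\iota(\theta)=\iota(0)-\theta$ by density of orbits. This map of $\T^n$ has a fixed point, whereas $\iota$ has none.

\emph{Heights separate the tori.} By Definition \ref{D:KAM}(ii), there is $f\in C^\infty(M)$ with no critical point on the image of $\pi\circ\Phi$. Indeed, the critical points of a Morse function can be moved into any open set by a diffeomorphism. Define the locally Lipschitz function
\[
H(\nu):=\max_{\theta\in\T^n}f\big(\pi\Phi(\theta,\nu)\big).
\]
At a maximizing $\theta$, the $\theta$-derivative of the submersion $f\circ\pi\circ\Phi$ vanishes, so its $\nu$-derivative does not. That $\nu$-derivative equals $\nabla H(\nu)$ whenever $H$ is differentiable at $\nu$. Thus $\nabla H\ne0$ almost everywhere. The gradient of a Lipschitz function vanishes almost everywhere on each level set, so
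\begin{equation}\label{E:null}
\text{every level set of $H$ has measure zero.}
\end{equation}

Fix a density point $\nu_0\in\Omega$. By the first observation and Sard's theorem, we may choose a regular value $x_0$ of $\pi|_{\Lambda_{\nu_0}}$ in $\pi(\Lambda_{\nu_0})$. Identify $S^*_{x_0}M$ with $S^{n-1}$ through an isometry $e_0$. For $\nu$ in a small ball $B'$ around $\nu_0$, the point $x_0$ is still a regular value, and
\[
\Lambda_\nu\cap S^*_{x_0}M=\{\xi_1(\nu),\dots,\xi_m(\nu)\}
\]
with $\xi_a$ smooth in $\nu$. Let $\rho_a(\nu)>0$ be the square root of the Jacobian $|d\theta/dv_g|$ of $\Lambda_\nu$ at $\xi_a(\nu)$. It is continuous in $\nu$. The fiber $S^*_{x_0}M$ is transverse to the tori, so after shrinking $B'$ the map $\xi_1$ is a diffeomorphism onto an open subset of $S^{n-1}$. By the second observation we may also assume that $\Phi(\T^n\times B')$ is disjoint from its image under $\iota$.

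Let $\Omega'$ be the set of density points of $\Omega$ in $\Omega\cap B'$. Proposition \ref{P:density} with $A=\xi_1(\Omega')$ gives $\nu_1,\dots,\nu_L\in\Omega'$, with $L\ge1$, such that
\[
\Big\|F-\sum_{l=1}^L2\gamma_l\cos\big(\xi_1(\nu_l)\cdot y+t_l\big)\Big\|_{C^k(B_R)}<\frac\ep4,\qquad \gamma_l>0 .
\]
The sheets $a\ge2$ cannot be switched off, so we cancel them in pairs. By \eqref{E:null} there are $\nu_l^+,\nu_l^-\in\Omega\cap B'$, as close to $\nu_l$ as we wish, such that the $2L$ numbers $H(\nu_l^\pm)$ are distinct. Put $t_{l,1}^\pm=t_l$. For $a\ge2$ put $t_{l,a}^+=0$ and $t_{l,a}^-=\pi$. If $\nu_l^\pm$ are close enough to $\nu_l$, then
\[
F_0(y):=\sum_{l=1}^L\sum_\pm\frac{\gamma_l}{\rho_1(\nu_l)}\sum_{a=1}^m\rho_a(\nu_l^\pm)\cos\big(\xi_a(\nu_l^\pm)\cdot y+t_{l,a}^\pm\big)
\]
satisfies
\begin{equation}\label{E:F0}
\norm{F-F_0}_{C^k(B_R)}<\ep/2 .
\end{equation}

Relabel the $K=2L$ tori $\Lambda_{\nu_l^\pm}$ as $\Lambda_1,\dots,\Lambda_K$, so that their heights satisfy $H_1<\dots<H_K$, and set $H_0=-\infty$. The $2K$ tori $\Lambda_p,\iota\Lambda_p$ are pairwise disjoint. For each $p$, the set $\pi(\Lambda_p)\cap\{f>H_{p-1}\}$ has nonempty interior, by the first observation. It therefore contains a point $x_p$ that is a regular value of $\pi$ on all $K$ tori.

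For $0\le p\le K$ choose a small closed ball $D_p'$ centered at $x_p$ that consists of such regular values, with $D_p'\subset\{f>H_{p-1}\}$ when $p\ge1$. Let $D_p$ be the concentric ball of half the radius, and set
\[
D=\bigcup_{p=0}^KD_p,\qquad D'=\bigcup_{p=0}^KD_p'.
\]
Over a neighborhood of each $D_p'$, the union of the tori is a finite nonempty union of graphs $x\mapsto dS_b(x)$ with $|\nabla S_b|=1$. We call these graphs \emph{sheets}. For a sheet $b$, let $p(b)$ be the index of its torus, let $\theta_b(x)$ be the coordinate of the point $dS_b(x)$, and let $\rho_b=|d\theta_b/dv_g|^{1/2}$. At each point $x$,
\begin{equation}\label{E:distinct}
\text{the covectors $\pm dS_b(x)$ are pairwise distinct.}
\end{equation}
Let $\mathcal B$ be the set of sheets over $D_0'$. In this notation
\begin{equation}\label{E:F0b}
F_0(y)=\sum_{b\in\mathcal B}c_{p(b)}\,\rho_b(x_0)\cos\big(dS_b(x_0)e_0y+\tau_b\big)
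\end{equation}
for constants $c_1,\dots,c_K>0$ and $\tau_b\in\R$. None of these choices depends on $\lambda$.

\subsection{Control of averages and phases}
On $\Lambda_p\cong\T^n$ the flow is generated by $X=\omega_p\cdot\partial_\theta$. On a sheet $b$ this vector field projects to $\nabla S_b$. Write $\av{a}_p$ for the mean of a function $a$ on $\Lambda_p$. Since $\omega_p$ is Diophantine, Fourier series show that $X$ is invertible on smooth functions of mean zero, with a fixed loss of derivatives. We regard a function $V$ on $M$ as a function on $\Lambda_p$ through $\pi$, and let $\vartheta_p[V]$ be the solution with mean zero of
\[
2X\vartheta_p[V]=V-\av V_p .
\]
For $1\le p\le K$ fix $V_p\ge0$, smooth and supported in $D_p$, with $V_p(x_p)>0$. Then $\av{V_p}_p>0$. Also $\av{V_p}_{p'}=0$ for $p'<p$, because $f\le H_{p-1}$ on $\pi(\Lambda_{p'})$. Hence
\begin{equation}\label{E:triangular}
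\text{the matrix $\big(\av{V_p}_{p'}\big)_{1\le p,p'\le K}$ is invertible.}
\end{equation}

\begin{lemma}\label{L:onto}
On real smooth functions supported in $D$, the linear map
\[
T(V)=\Big(\big(\av V_p\big)_{1\le p\le K},\ \big(\vartheta_{p(b)}[V](\theta_b(x_0))\big)_{b\in\mathcal B}\Big)\in\R^K\times\R^{\mathcal B}
\]
is surjective.
\end{lemma}

\begin{proof}
The image of $T$ is a closed subspace, and by \eqref{E:triangular} it projects onto $\R^K$. It suffices to show that its closure contains $(0,\mathbf e_b)$ for each standard basis vector $\mathbf e_b$ of $\R^{\mathcal B}$.

By \eqref{E:distinct}, no $\nabla S_{b'}(x_0)$ with $b'\ne b$ is parallel to $\nabla S_b(x_0)$. Using flow box coordinates for $\nabla S_b$, we find a real function $\psi$ near $x_0$ such that
\[
\psi(x_0)=0,\qquad \nabla S_b\cdot\nabla\psi=0,\qquad \nabla S_{b'}\cdot\nabla\psi\ne0\quad(b'\ne b).
\]
Let $\zeta$ be supported in this neighborhood and in $D_0$, with $\zeta(x_0)=1$. For a large parameter $t$ set
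\[
V^t:=2(\nabla S_b\cdot\nabla\zeta)\cos(t\psi).
\]
On each torus, $V^t$ is a sum of functions compactly supported in the sheets over $D_0$. On the sheet $b$ it equals $2X(\zeta\cos t\psi)$. On any other sheet $X\psi\ne0$, and we may use repeatedly the identity
\[
ae^{it\psi}=X\Big(\frac{a}{itX\psi}e^{it\psi}\Big)-X\Big(\frac{a}{itX\psi}\Big)e^{it\psi}.
\]
After $N$ steps, $V^t=2Xw+w'$ on that sheet, where $w$ and $w'$ have compact support in it, $\sup|w|\le C/t$, and $\norm{w'}_{C^s}\le Ct^{s-N}$. Choose $s$ larger than the loss of derivatives in $X^{-1}$, and take $N>s$.

It follows that $\av{V^t}_p\to0$ for all $p$. Moreover, up to a uniformly small error and the subtraction of its mean, $\vartheta_p[V^t]$ equals $\zeta\cos t\psi$ on the sheet $b$ and $0$ elsewhere. That mean tends to $0$ because $d\psi\ne0$. Hence $T(V^t)\to(0,\mathbf e_b)$ as $t\to\infty$.
\end{proof}

\subsection{Quasimodes with a common eigenvalue}\label{S:WKB}
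We recall the calculus of oscillatory functions on a compact invariant Lagrangian manifold \cite{Dui,MF}, in the form used for invariant tori in \cite{CdV,Laz}. For each $h$ choose $\alpha_p\in[0,2\pi)^n$ so that the closed form $h^{-1}\xi\,dx+\alpha_p\cdot d\theta$ satisfies the Bohr--Sommerfeld--Maslov conditions on $\Lambda_p$. Set $\beta_p=2\alpha_p\cdot\omega_p$, which is bounded. Maslov's canonical operator, with the amplitude multiplied by $e^{i\alpha_p\cdot\theta}$, is a linear map $I_p:C^\infty(\Lambda_p)\to C^\infty(M)$. For families $a,a'$ and $V$ that are $O(1)$, it has the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item $\norm{I_pa}_{H^s}=O(h^{-s})$ for $s\ge0$, and $(I_pa,I_pa')_{L^2}=\av{a\overline{a'}}_p+O(h)$.
\item There is a family $r=O(1)$ such that
\[
(h^2\Delta-1-hV)I_pa=hI_p\big((-2iX+\beta_p-V)a+hr\big)+O(h^\infty).
\]
\item On a neighborhood of each of the balls $D_0',\dots,D_K'$,
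\[
I_pa=\sum_{b:\,p(b)=p}\rho_b\,e^{i(S_b/h+\sigma_b)}\big(a\circ\theta_b+O(h)\big)+O(h^\infty).
\]
The real functions $\sigma_b$ depend on $h$ but not on $a$, and $d\sigma_b=O(1)$.
\end{enumerate}
The transport operator in (W2) has this form because $d\theta$ is invariant and the subprincipal symbol of $\Delta$ vanishes. Subtracting two instances of (W2) gives
\begin{equation}\label{E:mult}
V I_pa=I_p\big(Va+O(h)\big)+O(h^\infty).
\end{equation}

\begin{lemma}\label{L:WKB}
Let $V^0=O(1)$ be real and supported in $D$, with $\av{V^0}_p=\beta_p$ for all $p$. Set $\vartheta_p=\vartheta_p[V^0]$. There are a real $V=V^0+O(h)$ supported in $D$, and amplitudes $a_p=e^{i\vartheta_p}+O(h)$, such that
\[
(h^2\Delta-1-hV)I_pa_p=O(h^\infty),\qquad p=1,\dots,K .
\]
\end{lemma}

\begin{proof}
We construct, by induction on $j\ge1$, functions $V$ and $a_p$ of the stated form with
\begin{equation}\label{E:induct}
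(h^2\Delta-1-hV)I_pa_p=h^{j+1}I_pr_p+O(h^\infty),\qquad r_p=O(1).
\end{equation}
We have $(-2iX+\beta_p-V^0)e^{i\vartheta_p}=0$. By (W2), the case $j=1$ holds with $V=V^0$ and $a_p=e^{i\vartheta_p}$.

Assume \eqref{E:induct} and pair it with $I_pa_p$. The left side becomes real, since the operator is self-adjoint. By (W1), the numbers $z_p=\av{r_pe^{-i\vartheta_p}}_p$ therefore satisfy $\operatorname{Im}z_p=O(h)$. By \eqref{E:triangular}, there is a real combination $V'=O(1)$ of $V_1,\dots,V_K$ with $\av{V'}_p=\operatorname{Re}z_p$ for all $p$. Solve
\[
2iXw_p=r_pe^{-i\vartheta_p}-V'-i\operatorname{Im}z_p,\qquad w_p=O(1),
\]
which is possible because the right side has mean zero. Replace $V$ by $V+h^jV'$, and $a_p$ by $a_p+h^je^{i\vartheta_p}w_p$. By (W2) and \eqref{E:mult}, the new remainder in \eqref{E:induct} is
\[
e^{i\vartheta_p}\big(r_pe^{-i\vartheta_p}-V'-2iXw_p\big)+O(h)=O(h).
\]
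This gives \eqref{E:induct} for $j+1$. Borel summation of the corrections completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{P:quasi}}
Fix a small radius $r_0$, with $B(x_0,r_0)\subset D_0$, and a large integer $Q$. Both are specified below. Divide $(\R/2\pi\Z)^{\mathcal B}$ into $Q^{|\mathcal B|}$ cubes of side $2\pi/Q$, and consider the map $x\mapsto(\lambda S_b(x))_{b\in\mathcal B}$ on $B(x_0,r_0)$. One of the cubes has a preimage $Y$ with
\[
\vol Y\ge Q^{-|\mathcal B|}\vol B(x_0,r_0)=:2c .
\]
Pick $x_*\in Y$. Applying a fixed right inverse of the map $T$ of Lemma \ref{L:onto}, we choose $V^0$ such that $\av{V^0}_p=\beta_p$ for all $p$ and
\begin{equation}\label{E:phase}
\vartheta_{p(b)}[V^0](\theta_b(x_0))\equiv\tau_b-\lambda S_b(x_*)-\sigma_b(x_0)\pmod{2\pi},\qquad b\in\mathcal B .
\end{equation}
We take the representatives on the right in $[0,2\pi)$. Then $V^0$ stays in a bounded subset of a fixed finite dimensional space, independently of $\lambda$, $r_0$ and $Q$.

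Let $V$ and $a_p$ be given by Lemma \ref{L:WKB}, and define
\[
u:=\operatorname{Re}\sum_{p=1}^Kc_p\,I_pa_p .
\]
Since $V$ is real, (Q1) follows from Lemma \ref{L:WKB}, (W1) and (W3). By (W3) and Taylor's formula, uniformly for $x\in D'$ and in every $C^s$ norm on a fixed ball,
\begin{equation}\label{E:blowup}
u^{x,e}(y)=\sum_bc_{p(b)}\,\rho_b(x)\cos\big(dS_b(x)ey+\Theta_b(x)\big)+O(h).
\end{equation}
Here the sum is over the sheets above $x$, and
\[
\Theta_b=\lambda S_b+\sigma_b+\vartheta_{p(b)}\circ\theta_b .
\]

Suppose that (Q2) fails for some $r$. Then there are $\lambda_j\to\infty$, $\delta_j\to0$ and $x^{(j)}\in D'$ such that $|u|<\delta_j$ on half the volume of $B(x^{(j)},r/\lambda_j)$. Pass to a subsequence along which the points, the frames, and the phases $\Theta_b$ modulo $2\pi$ converge. By \eqref{E:blowup} and \eqref{E:distinct}, the rescaled functions converge uniformly to a function of the kind considered in Proposition \ref{P:nondeg}. This contradicts that proposition.

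To prove (Q3), extend $e_0$ to a smooth orthonormal frame on $D_0$. For $x\in Y$, relation \eqref{E:phase} and the bounds on $d\sigma_b$ and $d\vartheta_p$ give
\[
\dist\big(\Theta_b(x)-\tau_b,\,2\pi\Z\big)\le 2\pi/Q+Cr_0,
\]
with $C$ independent of $\lambda$, $r_0$ and $Q$. Comparing \eqref{E:blowup} with \eqref{E:F0b}, we obtain
\[
\norm{u^{x,e}-F_0}_{C^k(B_R)}\le C(Q^{-1}+r_0)+O(h),\qquad x\in Y.
\]
Choose $Q$ and $r_0$ so that $C(Q^{-1}+r_0)<\ep/8$. Then (Q3) follows from \eqref{E:F0} for large $\lambda$. \qed

\section{Local Results: Proof of Theorems \ref{T:Local} and \ref{T:Perturb}}\label{S:localproof}

By Weyl's law, an interval $[E,E+1]$ contains $O(E^{n/2})$ eigenvalues of $\Delta=\Delta_g$. We may therefore restrict $\lambda$ to a sequence tending to infinity along which
\begin{equation}\label{E:gap}
\dist(\lambda^2,\operatorname{spec}\Delta)\ge c_0\lambda^{-n}
\end{equation}
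for some $c_0>0$. Let $u$ and $V$ be given by Proposition \ref{P:quasi}, and set $P=\Delta-\lambda^2-\lambda V$.

\subsection{From quasimodes to exact solutions}

\begin{lemma}\label{L:observe}
There are $\delta,C>0$ such that, for large $\lambda$ satisfying \eqref{E:gap} and all real $w\in H^2(M)$,
\[
\norm w\le C\lambda^{n+1}\big(\norm{Pw}+\norm{w}_{L^2(E)}\big),\qquad E:=\{|u|\ge\delta\}.
\]
\end{lemma}

\begin{proof}
Suppose that $E$ fills at least half of a ball $U$ of radius $rh$. Poincar\'e's inequality gives
\[
\norm w^2_{L^2(U)}\le C_0r^2h^2\norm{\nabla w}^2_{L^2(U)}+C_0\norm w^2_{L^2(U\cap E)} .
\]
Cover $D'$ by such balls, centered in $D'$, with overlap at most $C_1$. The constants $C_0$ and $C_1$ do not depend on $r$ when $rh$ is small. Fix $r$ with $C_0C_1r^2\le1/4$, and take $\delta$ from (Q2). For any smooth cutoff $0\le\zeta\le1$ supported in $D'$ we obtain
\begin{equation}\label{E:Poincare}
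\norm{\zeta w}^2\le\tfrac14h^2\norm{\nabla(\zeta w)}^2+C\norm w^2_{L^2(E)} .
\end{equation}
On the other hand, $\norm{\nabla(\zeta w)}^2=\int\zeta^2w\Delta w+\int w^2|\nabla\zeta|^2$. Substituting $\Delta w=Pw+(\lambda^2+\lambda V)w$, we find for small $h$ that
\[
h^2\norm{\nabla(\zeta w)}^2\le2\norm{\zeta w}^2+h^2\norm{\zeta w}\,\norm{Pw}+C_\zeta h^2\norm w^2_{L^2(\supp\zeta)} .
\]
Inserting this in \eqref{E:Poincare} yields
\[
\norm{\zeta w}\le C_\zeta\big(\norm w_{L^2(E)}+\norm{Pw}+h\norm w_{L^2(\supp\zeta)}\big).
\]
Apply this to $n+2$ cutoffs supported in $D'$, the first equal to $1$ on $D$ and each later one equal to $1$ on the support of the one before. The result is
\begin{equation}\label{E:onD}
\norm w_{L^2(D)}\le C\big(\norm w_{L^2(E)}+\norm{Pw}+h^{n+2}\norm w\big).
\end{equation}
Finally, \eqref{E:gap} and $\supp V\subset D$ give
\[
\norm w\le C\lambda^n\norm{(\Delta-\lambda^2)w}\le C\lambda^n\big(\norm{Pw}+\lambda\norm w_{L^2(D)}\big).
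\]
We substitute \eqref{E:onD} and absorb the resulting term $Ch\norm w$ on the left.
\end{proof}

\begin{proposition}\label{P:exact}
For large $\lambda$ satisfying \eqref{E:gap}, there are real smooth functions $v=u+O(h^\infty)$ and $W=\lambda V+O(h^\infty)$ such that
\[
\ker(\Delta-\lambda^2-W)=\R v .
\]
\end{proposition}

\begin{proof}
Fix a smooth function $\chi_0$ with $\chi_0(t)=0$ for $|t|\le1/2$ and $\chi_0(t)=1$ for $|t|\ge1$. Set $\chi=\chi_0(u/\delta)$. The operator $P^2+\chi^2$ is elliptic and self-adjoint. By Lemma \ref{L:observe} it is bounded below by a positive multiple of $\lambda^{-2n-2}$. Let $z$ solve
\[
(P^2+\chi^2)z=-Pu .
\]
By (Q1), $\norm z=O(h^N)$ for every $N$. The principal part of $P^2+\chi^2$ is $\Delta^2$, and each $C^s$ norm of the remaining coefficients is bounded by a power of $\lambda$. Elliptic regularity and interpolation therefore give $z=O(h^\infty)$.

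Put $v_0=u+Pz$. Then $Pv_0=-\chi^2z$. On $\supp\chi$ we have $|u|\ge\delta/2$, so $|v_0|\ge\delta/4$ there for large $\lambda$. Hence
\[
W_0:=\lambda V-\chi^2z/v_0
\]
is smooth and equals $\lambda V+O(h^\infty)$. The operator $L=\Delta-\lambda^2-W_0$ satisfies $Lv_0=0$, and $v_0\ne0$ by (Q2).

It remains to remove the rest of the kernel. Fix $\lambda$, a ball $U$ on which $v_0$ does not vanish, and $0\le\psi\in C_c^\infty(U)$ not identically zero. For small $t$ set
\[
v_t=v_0+t\psi,\qquad W_t=W_0+t\,\frac{L\psi}{v_t}.
\]
Then $(\Delta-\lambda^2-W_t)v_t=0$. We claim that the kernel is one dimensional for all small $t\ne0$.

Otherwise there are nonzero $t_j\to0$ and $L^2$-normalized $w_j\perp v_{t_j}$ with $Lw_j=(W_{t_j}-W_0)w_j$. By elliptic estimates, a subsequence converges to a normalized $w\in\ker L$ with $w\perp v_0$. Pair the equation for $w_j$ with $w$, divide by $t_j$, and pass to the limit. This gives
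\[
0=\int\frac{L\psi}{v_0}\,w^2=\int\psi\,L\Big(\frac{w^2}{v_0}\Big)=-2\int\psi\,v_0\Big|\nabla\frac w{v_0}\Big|^2 .
\]
For the last equality, use $L(av_0)=-v_0^{-1}\operatorname{div}(v_0^2\nabla a)$ on $U$, first with $a=w/v_0$ and then with $a=(w/v_0)^2$. Since $v_0$ has constant sign on $U$, it follows that $w$ is a multiple of $v_0$ on an open set. By unique continuation this holds on all of $M$, which contradicts $w\perp v_0$.

We take $v=v_t$ and $W=W_t$, with $t=t(\lambda)\ne0$ so small that $v-v_0$ and $W-W_0$ are $O(h^\infty)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Perturb}}
We convert the potential of Proposition \ref{P:exact} into a conformal factor. Note that $W/\lambda^2=O(h)$.

If $n=2$, let $g_\lambda=(1+W/\lambda^2)g$ and $\varphi=v$. Then $\Delta_{g_\lambda}=(1+W/\lambda^2)^{-1}\Delta$, and so $\ker(\Delta_{g_\lambda}-\lambda^2)=\R\varphi$.

If $n\ge3$, put $\kappa=\frac{n+2}{n-2}$. For a positive function $\mu$ and $g_\lambda=\mu^{4/(n-2)}g$, every smooth $w$ satisfies
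\begin{equation}\label{E:conformal}
(\Delta_{g_\lambda}-\lambda^2)\frac w\mu=\mu^{-\kappa}\Big(\Delta-\frac{\Delta\mu}\mu-\lambda^2\mu^{\kappa-1}\Big)w .
\end{equation}
We therefore solve $\Delta\mu+\lambda^2\mu^\kappa=(\lambda^2+W)\mu$. With $\mu=1+\eta$ this equation becomes
\[
\eta=\big(\Delta+(\kappa-1)\lambda^2\big)^{-1}\Big[W(1+\eta)-\lambda^2\big((1+\eta)^\kappa-1-\kappa\eta\big)\Big].
\]
For each integer $s>n/2$, the space $H^s(M)$ is an algebra, and the resolvent has norm $O(\lambda^{-2})$ on it. For large $\lambda$, the right side is thus a contraction on a ball of radius $C_sh$ in $H^s$. The fixed point is smooth by elliptic regularity. By uniqueness in a small ball of $H^n$, it does not depend on $s\ge n$. Hence $\mu=1+O(h)$. Setting $\varphi=v/\mu$, we deduce from \eqref{E:conformal} that $\ker(\Delta_{g_\lambda}-\lambda^2)=\R\varphi$.

In both cases $g_\lambda=g+O(h)$ and $\varphi=(1+O(h))u+O(h^\infty)$. Let $x\in Y$, and multiply the frame $e$ of (Q3) by a scalar $1+O(h)$ to make it orthonormal for $g_\lambda$. In coordinates dilated by $\lambda$, the two maps $y\mapsto\exp_x(ey/\lambda)$, for $g$ and for $g_\lambda$, differ by $O(h)$ in $C^k(B_R)$. By the derivative bounds in (Q1), the function $\varphi^{x,e}$ computed in $g_\lambda$ then differs from $u^{x,e}$ by $O(h)$ in $C^k(B_R)$. So $Y\subset\mathcal X_\test(\varphi)$ for large $\lambda$, and $\vol_{g_\lambda}Y>c$. \qed

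\subsection{Proof of Theorem \ref{T:Local}}
Let $\mathcal U$ be as in \eqref{E:U}, and fix a test $\test$. For positive integers $m,J$, let $\mathcal G_{m,J}$ be the set of $g\in\mathcal U$ that have a simple eigenvalue larger than $J$ with an eigenfunction $\varphi$ satisfying $\vol_g\mathcal X_\test(\varphi)>1/m$.

This set is open. Indeed, the strict inequality defining $\mathcal X_\test(\varphi)$ holds with a uniform margin on a compact subset of volume larger than $1/m$. A simple eigenvalue, its eigenfunction, the exponential map and the volume all depend continuously on $g$.

Taking closures in $\mathcal U$, define the closed sets
\[
\mathcal C_m:=\bigcap_{J\ge1}\overline{\mathcal G_{m,J}} .
\]
Theorem \ref{T:Perturb} applies to every $g\in\mathcal U$, and it shows that $\mathcal U=\bigcup_m\mathcal C_m$. Since $\mathcal U$ is a Baire space, the union of the interiors $\mathcal C_m^\circ$ is open and dense. For each $m$ and $J$, the open set $\mathcal G_{m,J}$ is dense in $\mathcal C_m^\circ$, so $\mathcal C_m^\circ\setminus\mathcal G_{m,J}$ is nowhere dense. Hence
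\[
\mathcal R_\test:=\Big(\bigcup_m\mathcal C_m^\circ\Big)\setminus\bigcup_{m,J}\big(\mathcal C_m^\circ\setminus\mathcal G_{m,J}\big)
\]
is residual in $\mathcal E(M)$. Each $g\in\mathcal R_\test$ lies in $\mathcal C_m^\circ$ for some $m$, and then it lies in $\mathcal G_{m,J}$ for all $J$. This is the assertion of the theorem for $\test$, with $c=1/m$.

The frequency $1$ functions form a separable subspace of $C^\infty(\R^n)$. Let $\mathcal R$ be the intersection of the sets $\mathcal R_\test$, where $F$ runs over a countable dense subset, $R$ and $k$ over the positive integers, and $\ep$ over the positive rationals. The assertion for an arbitrary test follows from the triangle inequality. \qed

\section{Global Result: Proof of Theorem \ref{T:Global}}\label{S:global}

Let $\mathcal R$ be the set given by Theorem \ref{T:Local}, and fix $g\in\mathcal R$. For a test $\test$ there are $c>0$, infinitely many indices $j$, and nonzero numbers $s_j$ such that
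\[
\vol_g\mathcal X_\test(s_j\varphi_j)>c.
\]
Choose a maximal $3R/\lambda_j$-separated subset of $\mathcal X_\test(s_j\varphi_j)$. The balls of radius $3R/\lambda_j$ about its points cover $\mathcal X_\test(s_j\varphi_j)$. It therefore has at least a constant times $\lambda_j^n$ points, which is at least $c'j$ by Weyl's law. We have thus found $c'j$ disjoint closed balls of radius $R/\lambda_j$, on each of which a rescaling of $s_j\varphi_j$ is $\ep$-close to $F$ in $C^k$. It remains to choose the tests.

For \eqref{E:domains}, take $F(y)=\int_{S^{n-1}}\cos(\xi\cdot y)\,d\xi$. This radial function is positive at $0$ and negative on some sphere $|y|=R$. If $\ep$ is small, $s_j\varphi_j$ is positive at the center of each of our balls and negative on its boundary. Each ball then contains a nodal domain, so $N(\varphi_j)\ge c'j$.

For the first relation in \eqref{E:crits}, take $F(y)=\cos y_1+\dots+\cos y_n$ and $R>\pi\sqrt n$. The points of $\{0,\pi\}^n$ are nondegenerate critical points of $F$, and every index occurs among them. They persist under $C^2$-small perturbations. Each ball therefore contains nondegenerate critical points of $\varphi_j$ of every index.

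For the second relation we use a theorem of Canzani and Sarnak \cite{CS}. For every closed connected hypersurface $\Sigma\subset\R^n$, there is a frequency $1$ function $F$ whose zero set has a compact regular component diffeomorphic to $\Sigma$. Choose $R$ so that this component lies in the interior of $B_R$. By the implicit function theorem it persists under $C^1$-small perturbations, and hence $N_\Sigma(\varphi_j)\ge c'j$. \qed

\subsection*{Proof of Corollary \ref{C:low}}
Let $r=1$, or let $M=S^2$ and $r=2$. For a positive integer $m$, let $\mathcal O_m$ be the set of $C^r$ metrics with the following property: some simple eigenvalue has an eigenfunction that is negative on the boundaries of $m$ disjoint closed coordinate balls, and positive at a point inside each. Such an eigenfunction has at least $m$ nodal domains.

The set $\mathcal O_m$ is open, since simple eigenfunctions depend continuously on the metric in the uniform norm. By the proof of \eqref{E:domains}, it contains $\mathcal R$. The set $\mathcal R$ is $C^\infty$-dense in $\mathcal E(M)$, and $\mathcal E(M)$ is $C^r$-dense by Section \ref{S:sufficient}. Thus $\bigcap_m\mathcal O_m$ is residual, and every metric in it satisfies \eqref{E:HO}. \qed

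\end{document}
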